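\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thmA}{Theorem \ref{thm:beta}}
\newtheorem*{corA}{Corollary \ref{cor:self}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fib}{\operatorname{fib}}

\title{Beta families arising from stunted skeleta of $T(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that $\beta_{sp^n/j}$ is a permanent cycle in the Adams--Novikov spectral sequence for the sphere whenever $s,n\geq1$ and $1\leq j<(p-1)p^{n-1}$. At $p=3$ this is the range $j<2\cdot3^{n-1}$, which extends the range $j\leq 8$ of Belmont and Shimomura for all $n\geq3$. At larger primes the known ranges grew like $2^n$. The order of growth $p^n$ is best possible. The classes come from spherical classes in quotients of skeleta of Ravenel's spectrum $T(1)$, and no machine calculation is used.
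\end{abstract}

\maketitle

\section{Introduction}

At an odd prime $p$, the Adams--Novikov 2-line for the sphere was determined by Miller, Ravenel, and Wilson \cite[Theorem 2.6]{MRW}. For $p\nmid s$ and $n\geq1$ it contains nonzero classes $\beta_{sp^n/j}$ of order $p$ for
\[
1\leq j\leq p^n \quad (s=1),\qquad\qquad 1\leq j\leq p^n+p^{n-1}-1\quad (s>1).
\]
We ask how many of these are permanent cycles.

For $p\geq5$ and $n\geq2$, Oka \cite{Oka83} proved survival for $j\leq2^{n-1}(p-1)$, and for $j\leq 2^{n-1}p$ if $s>1$; see the summary in \cite[\S1]{HW}. For $n=2$ the range was enlarged to $j\leq p^2-2$ by Shimomura \cite{Shi10} and to $j\leq p^2-1$ by Hong and Wang \cite{HW}. At $p=3$, Behrens and Pemmaraju \cite{BP} constructed a $v_2^9$ self map on $S/(3,v_1)$. Belmont and Shimomura \cite{BS} constructed one on $S/(3,v_1^8)$, and deduced that $\beta_{9s/j}$ survives for $j\leq8$.

Oka's method for increasing $n$ is to raise a self map to the $p$th power, which doubles the range of $j$. Even if it is started from the best results for $n=2$, it gives no more than $j\leq2^{n-2}p^2$. This is an exponentially small fraction of the classes above. Our main result gives a fixed positive fraction.

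\begin{thmA}
Let $p$ be an odd prime. For all $s,n\geq1$, the classes
\[
\beta_{sp^n/j}\quad\text{for }1\leq j<(p-1)p^{n-1}
\]
are permanent cycles in the Adams--Novikov spectral sequence for the sphere, and they detect elements of order $p$.
\end{thmA}

At $p=3$ we obtain, for every $s\geq1$, the families
\begin{align*}
\beta_{27s/j}&\quad\text{for } j\leq17,\\
\beta_{81s/j}&\quad\text{for } j\leq53,\\
\beta_{243s/j}&\quad\text{for } j\leq161,
\end{align*}
and so on. The new bound exceeds $2^{n-2}p^2$ for $n\geq4$ when $p=3$, and for $n\geq3$ when $p\geq5$. For $n\leq2$ the earlier results are stronger. We do not reach the range $j<p^n$; see Remark \ref{rmk:limit}.

The theorem follows from the survival of $v_1^2v_2^{sp^n}$ in the spectral sequence for $S/(p,v_1^L)$, where $L=(p-1)p^{n-1}+1$ (Theorem \ref{thm:v2}). The factor $v_1^2$ is not needed once $\beta_1$ is coned off, and this gives a self map.

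\begin{corA}
For $n\geq1$ and $L=(p-1)p^{n-1}+1$, the spectrum $S/\beta_1\otimes S/(p,v_1^L)$ has a self map inducing multiplication by $v_2^{p^n}$ on $BP$-homology.
\end{corA}

The proof takes place in Ravenel's ring spectrum $T=T(1)$, which has $BP_*T=BP_*[t]$ and one cell for each power of $t$. There are two steps. First, we show that the cell $t^{sp^{n+1}}$ becomes spherical mod $p$ after we collapse the cells more than $(p-1)p^n$ places below it. Second, we use the class $v_2+v_1(t^p-v_1^{p-1}t)$ in the mod $p$ homotopy of $T$. Division by this polynomial replaces $t^p-v_1^{p-1}t$ by $-v_2/v_1$. We carry out the division on spectra, at the cost of exactly one power of $v_1$ for every $p$ cells. It turns the spherical class into $v_2^{sp^n}$.

Several ingredients come from earlier work. The stable summands of the double loop space of a sphere were used to construct infinite families by Mahowald \cite{Mah} and R.~Cohen \cite{RC}. The model in Section \ref{sec:stunted} is a graded form of the filtration of a path space by the James filtration of its base, which appears in the proof of the nilpotence theorem \cite{DHS}. The relation between $\beta_1$ and the $p$-cell skeleton of $T$ goes back to Toda and underlies Ravenel's method of infinite descent \cite[Chapter 7]{Rav}. Shimomura \cite{Shi96} used that skeleton at $p=3$ to remove the obstruction to a $v_2$ self map on $S/(3,v_1)$, and $S/\beta_1$ plays a similar role here.

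Section \ref{sec:notation} fixes notation and collects facts about low stems. Section \ref{sec:ops} constructs operations on $T$. The two steps above are carried out in Sections \ref{sec:stunted} and \ref{sec:division}. They are combined in Section \ref{sec:v2}, and Section \ref{sec:beta} deduces the main theorem.

\section{Notation and preliminaries}\label{sec:notation}

All spectra are localized at an odd prime $p$, and $q=2p-2$. We write $\otimes$ for the smash product, $H_*$ for mod $p$ homology, and $[X,Y]_k$ for $[\Sigma^kX,Y]$. The Adams--Novikov $E_2$ page of $X$ in stem $k$ and filtration $f$ is $E_2^{k,f}(X)$. The Hurewicz image of a homotopy class means its image in $BP$-homology.

Let $M=S/p$, with unital multiplication $\mu$ and Adams self map $\alpha:\Sigma^qM\to M$. We use the cofiber sequences
\[
S\xrightarrow{p}S\xrightarrow{i}M\xrightarrow{\delta}\Sigma S,\qquad
\Sigma^{mq}M\xrightarrow{\alpha^m}M\xrightarrow{i_m}S/(p,v_1^m)\xrightarrow{\delta_m}\Sigma^{mq+1}M.
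\]
Put $v_1^m=\alpha^mi\in\pi_{mq}M$ and $U=S/\beta_1=S^0\cup_{\beta_1}e^{pq-1}$.

The only input about the homotopy groups of spheres is the following; see \cite[\S4.4]{Rav}.

\begin{fact}\label{fact:low}
\begin{enumerate}
\item We have $\pi_{q-1}S=\Z/p\{\alpha_1\}$. If $0<k<2pq-4$ and $k\not\equiv-1\pmod q$, then $\pi_kS=0$, with the exceptions $\pi_{pq-2}S=\Z/p\{\beta_1\}$ and $\pi_{(p+1)q-3}S=\Z/p\{\alpha_1\beta_1\}$.
\item $E_2^{k,f}(S)=0$ if $k+f\not\equiv0\pmod q$, or if $f\geq4$ and $k<2pq-4$.
\end{enumerate}
\end{fact}

The group $[M,M]_k$ is built from $\pi_{k-1}S$, $\pi_kS$, and $\pi_{k+1}S$. Hence $[M,M]_q=\F_p\{\alpha\}$ and $[M,M]_{q+1}=0$. Also $[M,M]_{2q+1}$ is zero for $p\geq5$, and is generated by $\beta_1\otimes i\delta$ for $p=3$.

\begin{lemma}\label{lem:low}
\begin{enumerate}
\item We have $\mu(v_1\otimes1)\simeq\alpha$ and $\mu(1\otimes\alpha)\simeq\alpha\mu$.
\item There is a map $g:\Sigma^{2q}U\to M$ that restricts to $v_1^2$ on the bottom cell.
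\item $U$ has a unital multiplication. In particular $\beta_1\otimes1_U=0$.
\item Let $V=S/(p,v_1)$. If $\varphi:\Sigma^qV\to V$ satisfies $\varphi i_1=0$, then $1_U\otimes\varphi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first two maps lie in $\F_p\{\alpha\}$ and agree on $BP$-homology. The other two agree on the bottom cell of the first factor, so their difference comes from $[M,M]_{q+1}=0$.

(2) The obstruction lies in $\pi_{(p+2)q-2}M$, which vanishes by Fact \ref{fact:low}.

(3) Split $U\otimes U$ into the $\pm1$ eigenspaces of the transposition. The top class $e\in H_*U$ has odd degree, so the $+1$ summand has homology spanned by $1\otimes1$ and $e\otimes1+1\otimes e$. The two inclusions $U\to U\otimes U$ therefore project to the same equivalence with this summand. The projection is the required multiplication.

(4) Write $\varphi=h\delta_1$ with $h:\Sigma^{2q+1}M\to V$. The class $\delta_1h\in[M,M]_q$ is killed by $\alpha$, so it is zero. Thus $h=i_1\omega$ with $\omega\in[M,M]_{2q+1}$. Such an $\omega$ is a multiple of $\beta_1\otimes i\delta$ or is zero, so $1_U\otimes\omega=0$ by (3).
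\end{proof}

A \emph{filtered spectrum} is a sequence $Y_0\to Y_1\to\cdots$, with $Y_k=0$ for $k<0$. Filtered spectra form a symmetric monoidal $\infty$-category under Day convolution, and a spectrum is regarded as a constant sequence. We write $Y(r)_k=Y_{k-r}$, and $\sigma:Y(1)\to Y$ for the structure map. Maps $S^d(r)\to Y$ correspond to elements of $\pi_dY_r$. We refer to \cite{HA} for $\E_n$-algebras and their modules.

\section{Operations on $T(1)$}\label{sec:ops}

Let $T$ be the filtered $\E_1$-algebra obtained from $S$ by freely adjoining a nullhomotopy of $\alpha_1$ in filtration 1. That is, $T$ is the pushout of the two maps from the free algebra on $S^{q-1}(1)$ to $S$ given by $\sigma\alpha_1$ and by $0$. Its associated graded is the free algebra on $S^q(1)$. So $T_k/T_{k-1}=S^{kq}$, and $T_1$ is the cone on $\alpha_1$. The colimit is Ravenel's $T(1)$.

We have $BP_*T=BP_*[t]$, and $BP_*T_k$ consists of the polynomials of degree $\leq k$. For suitable choices of the generators $\alpha_1$ and $t$, this is the subcomodule algebra $BP_*[t_1]$ of $BP_*BP$. Put
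\[
u=t^p-v_1^{p-1}t.
\]
The formulas $\eta_R(v_1)=v_1+pt_1$ and $\eta_R(v_2)\equiv v_2+v_1t_1^p-v_1^pt_1\pmod p$ give primitives
\[
w=v_1+pt\in BP_qT_1,\qquad x=v_2+v_1u\in BP_{(p+1)q}(T_p\otimes M).
\]

\begin{lemma}\label{lem:w}
\begin{enumerate}
\item The elements $w$ and $x$ are Hurewicz images of homotopy classes, which we denote by the same letters. The Hurewicz map is injective on $\pi_{pq}(T_{p-1}\otimes M)$.
\item The maps $w\otimes1_M$ and $\sigma\otimes\alpha$ from $\Sigma^qM(1)$ to $T\otimes M$ are homotopic.
\item Left and right multiplication by $w$ are homotopic as maps $\Sigma^qT(1)\to T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fact \ref{fact:low}(2) holds for $T_k$ and $T_k\otimes M$, by the long exact sequences of Ext groups. So differentials have length at least $q+1$, and a class of positive filtration in a stem divisible by $q$ has filtration at least $q\geq4$. Since $(p+1)q-1<2pq-4$, this proves (1).

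It also shows that the Hurewicz map is injective on $\pi_q(T_1\otimes M)$. The two maps in (2) therefore agree on the bottom cell. They are homotopic because $\pi_{q+1}(T_1\otimes M)=0$.

For (3), the fiber of the fold map $(T\otimes T)_1=T_1\cup_ST_1\to T_1$ is $S^q$, with homology class $t\otimes1-1\otimes t$. This gives a sequence of $T$-bimodules
\[
\Sigma^qT\otimes T(1)\to T\otimes T\to T.
\]
It is a cofiber sequence, as one checks on the integral homology of the associated graded. The class $w$ defines a bimodule map $\Sigma^qT\otimes T(1)\to T$. The obstruction to extending it over $\Sigma^qT(1)$ is a class in $\pi_{2q}T_2$ with integral homology class $tw-wt=0$. As $\pi_qS=\pi_{2q}S=0$, the obstruction vanishes. The extension is homotopic to both multiplications.
\end{proof}

Let $S[a]=\bigoplus_{j\geq0}S^{jq}(j)$ be the free filtered $\E_1$-algebra on a class $a$ of degree $q$ and filtration 1. Adding $a$ to the given nullhomotopy of $\alpha_1$ defines an $\E_1$-map
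\[
\Delta:T\to T\otimes S[a]=\bigoplus_{j\geq0}\Sigma^{jq}T(j),\qquad t\mapsto t+a.
\]
The sum is finite in each filtration, so it is also a product. Let $d_j:T\to\Sigma^{jq}T(j)$ be the components of $\Delta$, and put $\partial_j=\sigma^jd_j:T\to\Sigma^{jq}T$. Then $d_0=1$, and on homology $\partial_jt^k=\binom kjt^{k-j}$. Define filtered maps
\[
D=\sum_{j\geq1}w^{j-1}d_j:T\to\Sigma^qT(1),\qquad
\Psi=\sum_{j\geq0}w^jd_j:T\to T,\qquad \bar D=\sigma D.
\]
On $BP$-homology,
\[
\Psi f=f(t+w),\qquad Df=\frac{f(t+w)-f(t)}{w}.
\]
On mod $p$ homology $w=0$, so $\Psi=1$ and $D=d/dt$.

\begin{lemma}\label{lem:D}
\begin{enumerate}
\item The Leibniz rule $D(fg)=D(f)g+\Psi(f)D(g)$ holds as a homotopy between filtered maps $T\otimes T\to\Sigma^qT(1)$.
\item As filtered maps, $\bar D\otimes1_M\simeq\sum_{j\geq1}\partial_j\otimes\alpha^{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Delta$ is multiplicative,
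\[
D(fg)=\sum_{i+l\geq1}w^{i+l-1}d_i(f)d_l(g).
\]
By Lemma \ref{lem:w}(3) we may move the factors $w$ freely. The terms with $l=0$ then add up to $D(f)g$, and the rest add up to $\Psi(f)D(g)$. Part (2) follows from Lemma \ref{lem:w}(2). In both parts the maps factor through a direct sum indexed by the terms, so it suffices to give the homotopies term by term.
\end{proof}

\section{Spherical classes in stunted skeleta}\label{sec:stunted}

Fix $s,n\geq1$. Throughout this section,
\[
m=sp^{n+1},\qquad \ell=(p-1)p^n,\qquad k=m-\ell-1.
\]
Thus $k+1=bp^n$ with $b=(s-1)p+1$. The only result of this section that is used later is the following.

\begin{proposition}\label{prop:rho}
There is a class $\rho\in\pi_{mq}((T_m/T_k)\otimes M)$ such that $\partial_j\rho=0$ for all $j\geq1$. Its Hurewicz image is $t^m+cv_1^\ell t^{m-\ell}$ for some $c\in\F_p$.
\end{proposition}

We construct $\rho$ in a universal example that carries an extra grading, called \emph{weight}. Let $A$ be the free $\E_2$-algebra in graded spectra on a class $y$ of degree $q-1$ and weight 1. Its weight pieces are the Snaith summands of $\Omega^2S^{q+1}$, and they are finite. By \cite[Chapter III]{CLM},
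\[
H_*A=E(\xi_0,\xi_1,\dots)\otimes\F_p[\zeta_1,\zeta_2,\dots],
\]
where $\xi_i$ and $\zeta_i$ have weight $p^i$ and degrees $p^iq-1$ and $p^iq-2$.

Left $A$-modules form a monoidal $\infty$-category. Let $\cT$ be the filtered $\E_1$-algebra in this category obtained by freely adjoining a nullhomotopy of $y$ in filtration 1. Its associated graded is $A\otimes S[t]$, where $t$ has degree $q$, weight 1, and filtration 1. Giving $a$ weight 1, we define $\Delta$ and $\partial_j$ on $\cT$ as before. The map $\partial_j$ lowers weight by $j$.

After forgetting weights, there is an $\E_2$-map $A\to S$ sending $y$ to $\alpha_1$. Base change along it is monoidal and preserves colimits, so it takes $\cT$ to $T$. We obtain a map of filtered spectra $\cT\to T$ that commutes with each $\partial_j$. On the associated graded it is $A\otimes S[t]\to S[t]$.

\begin{lemma}\label{lem:acyclic}
The colimit $\cT_\infty$ is contractible in positive weights.
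\end{lemma}

\begin{proof}
The augmentation $A\to S$ sending $y$ to $0$ extends to an algebra map $\cT_\infty\to S$. This is an equivalence in weights $\leq1$. Applying $S\otimes_A-$ along the augmentation gives an $\E_1$-map $S[t]\to S\otimes_AS$, again an equivalence in weights $\leq1$. The bar construction on the free $\E_2$-algebra on $S^{q-1}$ is the free $\E_1$-algebra on $S^q$ \cite[\S5.2.2]{HA}; this is the stable form of $B\Omega^2S^{q+1}\simeq\Omega S^{q+1}$. So the map $S[t]\to S\otimes_AS$ is an equivalence. The functor $S\otimes_A-$ preserves the lowest nonzero weight piece of a module, so $\cT_\infty\to S$ is an equivalence too.
\end{proof}

Let $P(e)$ be the weight $e$ part of $\cT_m/\cT_k$. It is a finite spectrum.

\begin{lemma}\label{lem:small}
For $e\leq m$, the spectrum $P(e)$ is contractible unless $e=m$ or $e=m-\ell$. The spectrum $P(m-\ell)$ is a sphere with homology class $t^{m-\ell}$. The homology of $P(m)$ has basis $t^m$ and $t^{m-p^n}\xi_n$, in degrees $mq$ and $mq-1$.
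\end{lemma}

\begin{proof}
The filtration of $\cT$ gives a multiplicative homology spectral sequence with $E^1=\F_p[t]\otimes H_*A$. Its differentials preserve weight and vanish on $H_*A$. By Lemma \ref{lem:acyclic} it converges to zero in positive weights. We claim that
\begin{equation}\label{eq:page}
E^{p^i}=\F_p[t^{p^i}]\otimes E(\xi_i,\xi_{i+1},\dots)\otimes\F_p[\zeta_{i+1},\zeta_{i+2},\dots],
\end{equation}
and that, up to units, the differentials are generated by
\[
d^{p^i}(t^{p^i})=\xi_i,\qquad d^{(p-1)p^i}(t^{(p-1)p^i}\xi_i)=\zeta_{i+1}.
\]
Assume \eqref{eq:page} for some $i$. The only classes of weight $p^i$ are $t^{p^i}$ and $\xi_i$, so they cancel. The next page is
\[
\F_p[t^{p^{i+1}}]\otimes E(t^{(p-1)p^i}\xi_i,\xi_{i+1},\dots)\otimes\F_p[\zeta_{i+1},\dots].
\]
It has four classes in weight $p^{i+1}$, namely $t^{p^{i+1}}$, $t^{(p-1)p^i}\xi_i$, $\xi_{i+1}$, and $\zeta_{i+1}$. It is too late for the first to hit the second. So the second hits the fourth, and the first hits the third on page $p^{i+1}$. This proves the claim for $i+1$.

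Each differential of length $p^i$ or $(p-1)p^i$ stays within an interval of filtrations of the form $[cp^{i+1},(c+1)p^{i+1})$. Since $p^n$ divides $k+1$, no differential of length less than $p^n$ crosses from filtration $>k$ to filtration $\leq k$. Hence the $E^{p^n}$ page for $\cT_\infty/\cT_k$ is the part of \eqref{eq:page}, with $i=n$, in filtration $\geq bp^n$.

In weights $\leq m$ we have $\cT_m=\cT_\infty$. Since $m=(b+p-1)p^n$, the classes of weight $\leq m$ on this page are
\[
t^{rp^n}\quad(b\leq r\leq b+p-1),\qquad t^{(r-1)p^n}\xi_n\quad(b<r\leq b+p-1).
\]
For $r>b$, the differential takes $t^{rp^n}$ to a unit times $r\,t^{(r-1)p^n}\xi_n$. As $b\equiv1\pmod p$, this is zero only for $r=b+p-1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rho}]
The spectrum $P(m)\otimes M$ is $(mq-2)$-connected, and $\pi_1S=0$. So the Hurewicz map from $\pi_{mq}(P(m)\otimes M)$ to $H_{mq}(P(m)\otimes M;\Z)=H_{mq}P(m)$ is an isomorphism. Let $\tilde\rho$ correspond to $t^m$, and let $\rho$ be its image in $\pi_{mq}((T_m/T_k)\otimes M)$.

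The class $\partial_j\tilde\rho$ lies in $\pi_{(m-j)q}(P(m-j)\otimes M)$. By Lemma \ref{lem:small} this group is zero for $j\geq1$ unless $j=\ell$. For $j=\ell$ it is $\F_p$, and it injects into $H_*(T_m/T_k)$. There the image of $\partial_\ell\tilde\rho$ is $\binom m\ell t^{m-\ell}$. This vanishes because
\begin{equation}\label{eq:lucas}
\binom mj\equiv0\pmod p\qquad\text{for }0<j<p^{n+1}.
\end{equation}
So $\partial_j\rho=0$ for all $j\geq1$.

Write the Hurewicz image of $\rho$ as $\sum_{k<i\leq m}c_it^i$, with $c_i\in BP_*/p$ and $c_m=1$. Suppose $k+1<i<m$, and let $j$ be the largest power of $p$ dividing $i$. Then $j\leq p^n$, so $j$ divides $k+1$, and hence $i-j>k$. Also $\binom ij\not\equiv0\pmod p$. Thus $\partial_j\rho=0$ forces $c_i=0$. By \eqref{eq:lucas}, $t^m$ is primitive in $BP_*(T_m/T_k)/p$. So $c_{k+1}$ is primitive in $BP_*/p$, and is therefore a scalar multiple of $v_1^\ell$.
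\end{proof}

\section{Division by $v_2+v_1u$}\label{sec:division}

In this section we map subquotients of $T$ to generalized Moore spectra. The remainder of a polynomial on division by $x$ has degree less than $p$. To make the remainder constant, we pass to the fiber of $\bar D$. For $r\geq-1$ put
\[
Z_r=\fib\bigl(\bar D:T_{pr+p-1}\to\Sigma^qT_{pr+p-1}\bigr).
\]
These form a tower with $Z_{-1}=0$. For $r\geq0$ let $B_r=Z_r/Z_{r-1}$.

\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item $B_r\simeq\Sigma^{prq}U$. In particular $Z_0\simeq U$.
\item For $-1\leq K<N$, the even degree part of $BP_*((Z_N/Z_K)\otimes M)$ injects into the $BP$-homology of $(T_{pN+p-1}/T_{pK+p-1})\otimes M$. Its image is free over $BP_*/p$ on the $u^b$ with $K<b\leq N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G$ be the $p$-cell complex $T_{pr+p-1}/T_{pr-1}$, desuspended so that its bottom cell is $S^0$. Let $G'$ be $G$ without its top cell. The map $\bar D$ lowers filtration and induces $d/dt$ on homology. So it factors as
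\[
G\to G/S^0\xrightarrow{\ \simeq\ }\Sigma^qG'\to\Sigma^qG.
\]
Its fiber therefore has cells in dimensions $0$ and $pq-1$. The attaching map is a desuspension of the composite $S^{pq-1}\to\Sigma^qG'\simeq G/S^0\to S^1$, whose first map attaches the top cell of $\Sigma^qG$.

If this composite were null, there would be a complex $G\cup e^{pq}$ whose quotient by $S^0$ is $\Sigma^qG$. The dual of $P^1$ acts on $H_*T$ as a unit times $d/dt$, so $P^1$ connects each pair of consecutive cells of $G$. Then $(P^1)^p$ would be nonzero on $G\cup e^{pq}$, contrary to the Adem relation $(P^1)^p=0$. So the attaching map is a unit multiple of $\beta_1$.

(2) Mod $p$ we have $w=v_1$ and $u(t+v_1)=u(t)$. For $0\leq a<p$ it follows that $D(t^au^b)=D(t^a)u^b$, where $D(t^a)=at^{a-1}+\text{lower terms}$. So the kernel of $\bar D$ has the stated basis. The cokernel contributes only to odd degrees.
\end{proof}

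\begin{lemma}\label{lem:chi}
There is a map of towers $\chi:\Sigma^{(p+1)q}Z_{r-1}\to Z_r\otimes M$ with the following properties.
\begin{enumerate}
\item The map $\bar\chi=(1\otimes\mu)(\chi\otimes1_M):\Sigma^{(p+1)q}Z_{r-1}\otimes M\to Z_r\otimes M$ induces multiplication by $x$ on even degree $BP$-homology.
\item For $r\geq1$, the induced map $\Sigma^{(p+1)q}B_{r-1}\to B_r\otimes M$ is homotopic to $\theta_r\otimes v_1$ for an equivalence $\theta_r:\Sigma^{pq}B_{r-1}\to B_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the fiber of $D:T_p\to\Sigma^qT_{p-1}$. There is a cofiber sequence $Z_0\to C\to S^{pq}$, and a filtered map $c:C(p)\to T$ with $Dc=0$. By Lemma \ref{lem:D}(1), the square of filtered spectra
\[
\begin{array}{ccc}
C(p)\otimes T&\xrightarrow{\quad c\cdot\quad}&T\\[2pt]
{\scriptstyle1\otimes\bar D}\big\downarrow\quad&&\quad\big\downarrow{\scriptstyle\bar D}\\[2pt]
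C(p)\otimes\Sigma^qT&\xrightarrow{\ \Psi(c)\cdot\ }&\Sigma^qT
\end{array}
\]
commutes up to homotopy. Choose a homotopy and take vertical fibers. This gives a map of towers $C\otimes Z_{r-1}\to Z_r$.

Consider the induced map $C\otimes B_{r-1}\to B_r$. Its restriction to $Z_0\otimes B_{r-1}$ is a suspension of a map $U\otimes U\to\Sigma^{pq}U$. Every such map is null: the cells of $U\otimes U$ lie in dimensions $0$, $pq-1$, and $2pq-2$, and $\pi_{pq-2}U=0$. So $C\otimes B_{r-1}\to B_r$ factors through a map $\theta_r:S^{pq}\otimes B_{r-1}\to B_r$.

The class $t^p\in H_*T_p$ is killed by $D$, so it lifts to a class in $H_{pq}C$, which maps to the generator of $H_*S^{pq}$. This class acts through both rows of the square as multiplication by $t^p$. In $H_*B_{r-1}$, the kernel of $\bar D$ contributes $t^{pr-p}$ and the cokernel contributes $t^{pr-1}$. Multiplication by $t^p$ takes these to the corresponding classes for $B_r$. Hence $\theta_r$ is an equivalence.

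Finally, $Dx\in\pi_{pq}(T_{p-1}\otimes M)$ has zero Hurewicz image, so it is zero by Lemma \ref{lem:w}(1). Lift $x$ to $\pi_{(p+1)q}(C\otimes M)$, and let $\chi$ be the action of this lift on the tower. Property (1) holds by construction. The lift projects to the coefficient of $t^p$ in $x$, which is $v_1\in\pi_qM$. This gives (2).
\end{proof}

\begin{proposition}\label{prop:R}
For $0\leq K<N$ there is a map
\[
R:\Sigma^{Nq}(Z_N/Z_K)\otimes M\to U\otimes S/(p,v_1^{N-K})
\]
that sends $u^b$ to $(-v_2)^bv_1^{N-b}$, on the bottom cell of $U$, for $K<b\leq N$.
\end{proposition}

\begin{proof}
We work in the stable $\infty$-category of pairs $(Y,\tau)$, where $Y$ is a spectrum and $\tau:\Sigma^qY\to Y$ is a map. For any spectrum $Y$, regard $Y\otimes M$ as a pair with $\tau=1\otimes\alpha$. Fix a homotopy $\mu(1\otimes\alpha)\simeq\alpha\mu$. This makes $\mu$ a map of pairs, so $\bar\chi$ is a map of towers of pairs. Let
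\[
Q_r=\operatorname{cofib}\bigl(\bar\chi:\Sigma^{(p+1)q}Z_{r-1}\otimes M\to Z_r\otimes M\bigr),
\]
with structure maps $\iota:Q_{r-1}\to Q_r$. Then $Q_0=U\otimes M$.

For $r\geq1$, Lemma \ref{lem:chi}(2) identifies the pair $Q_r/Q_{r-1}$ with $B_r\otimes V$. Here $V$ is the cofiber of the map of pairs $\mu(v_1\otimes1):\Sigma^qM\to M$. Its underlying spectrum is $S/(p,v_1)$, and its self map satisfies $\tau i_1=i_1\alpha=0$. By Lemmas \ref{lem:Z}(1) and \ref{lem:low}(4), $\tau$ is null on $Q_r/Q_{r-1}$.

A commutative square of spectra has a diagonal filler exactly when the induced map of cofibers is null. So there are maps of spectra $\varphi_r:\Sigma^qQ_r\to Q_{r-1}$ with
\[
\iota\varphi_r\simeq\tau,\qquad\varphi_r\iota\simeq\tau.
\]
It follows that $\varphi_r\tau\simeq\varphi_r\iota\varphi_r\simeq\tau\varphi_r$. Put $R_r=\varphi_1\cdots\varphi_r:\Sigma^{rq}Q_r\to Q_0$, with $R_0=1$. Then $R_r\iota\simeq\tau R_{r-1}$, and by iteration
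\begin{equation}\label{eq:square}
R_N\,\iota^{N-K}\simeq\tau^{N-K}R_K.
\end{equation}
Passing to cofibers gives a map $\Sigma^{Nq}Q_N/Q_K\to U\otimes S/(p,v_1^{N-K})$. Let $R$ be its composite with $(Z_N/Z_K)\otimes M\to Q_N/Q_K$.

The case $K=0$ of \eqref{eq:square} shows that $R_N(1)=v_1^N$. For $b<N$, the class $xu^b=v_2u^b+v_1u^{b+1}$ is zero in $BP_*Q_N$. Since $BP_*Q_0$ has no $v_1$-torsion, induction on $b$ gives $R_N(u^b)=(-v_2)^bv_1^{N-b}$. Reducing mod $v_1^{N-K}$ gives the formula for $R$.
\end{proof}

\section{Survival of $v_1^2v_2^{sp^n}$}\label{sec:v2}

\begin{theorem}\label{thm:v2}
Let $s,n\geq1$ and $L=(p-1)p^{n-1}+1$.
\begin{enumerate}
\item The class $v_2^{sp^n}\in E_2^{*,0}(U\otimes S/(p,v_1^L))$, on the bottom cell of $U$, is a permanent cycle.
\item The class $v_1^2v_2^{sp^n}\in E_2^{*,0}(S/(p,v_1^L))$ is a permanent cycle.
\end{enumerate}
\end{theorem}

\begin{proof}
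Put $N=sp^n$ and $K=N-L\geq0$. In the notation of Section \ref{sec:stunted}, $m=pN$ and $k=pK+p-1$. Map the class $\rho$ of Proposition \ref{prop:rho} to $(T_{m+p-1}/T_k)\otimes M$. There it is killed by every $\partial_j$ with $j\geq1$, and hence by $\bar D\otimes1_M$ by Lemma \ref{lem:D}(2). So it lifts to a class
\[
\rho'\in\pi_{mq}((Z_N/Z_K)\otimes M).
\]
Modulo $p$ and polynomials of degree $\leq k$ we have
\[
u^N=(t^{p^{n+1}}-v_1^\ell t^{p^n})^s\equiv t^m-sv_1^\ell t^{m-\ell},\qquad u^{K+1}\equiv t^{m-\ell}.
\]
By Lemma \ref{lem:Z}(2), the Hurewicz image of $\rho'$ is therefore $u^N+c'v_1^\ell u^{K+1}$ for some $c'\in\F_p$. The map $R$ of Proposition \ref{prop:R} sends this to
\[
(-v_2)^N+c'v_1^{\ell+L-1}(-v_2)^{K+1}\equiv(-v_2)^N\pmod{(p,v_1^L)}.
\]
Thus $\pm R\rho'$ is a homotopy class with Hurewicz image $v_2^N$, which proves (1).

By Lemma \ref{lem:low}(1) and (2), the map $\mu(g\otimes1):\Sigma^{2q}U\otimes M\to M$ commutes with $\alpha$. It induces a map $\Sigma^{2q}U\otimes S/(p,v_1^L)\to S/(p,v_1^L)$ that sends $1$ to $v_1^2$ in $BP$-homology. So (2) follows from (1).
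\end{proof}

\begin{corollary}\label{cor:self}
For $n\geq1$ and $L=(p-1)p^{n-1}+1$, the spectrum $S/\beta_1\otimes S/(p,v_1^L)$ has a self map inducing multiplication by $v_2^{p^n}$ on $BP$-homology.
\end{corollary}

\begin{proof}
Oka \cite{Oka79} showed that $S/(p,v_1^L)$ has a unital multiplication when $p$ is odd and $L\geq2$. So does $U$, by Lemma \ref{lem:low}(3). Multiply by the class of Theorem \ref{thm:v2}(1) with $s=1$.
\end{proof}

\section{Survival of beta elements}\label{sec:beta}

The maps $\delta$ and $\delta_j$ are zero on $BP$-homology. By the Geometric Boundary Theorem \cite[Theorem 2.3.4]{Rav}, the corresponding connecting homomorphisms on Ext take permanent cycles to permanent cycles, compatibly with the maps on homotopy groups. We denote these homomorphisms by $\delta$ and $\delta_j$ as well. For $j\leq p^n$ the class $v_2^{sp^n}$ is primitive mod $(p,v_1^j)$, and we set
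\[
\beta_{sp^n/j}=\delta\delta_j(v_2^{sp^n})\in E_2^{(s(p+1)p^n-j)q-2,\,2}(S).
\]
In the range $j<(p-1)p^{n-1}$ the correction terms of \cite{MRW} vanish mod $v_1^j$, so this agrees with the definition given there.

\begin{theorem}\label{thm:beta}
Let $p$ be an odd prime. For all $s,n\geq1$, the classes
\[
\beta_{sp^n/j}\quad\text{for }1\leq j<(p-1)p^{n-1}
\]
are permanent cycles in the Adams--Novikov spectral sequence for the sphere, and they detect elements of order $p$.
\end{theorem}

\begin{proof}
Let $L=(p-1)p^{n-1}+1$, so that $L-j\geq2$. The Adams map induces a self map of $S/(p,v_1^L)$ realizing $v_1$. By Theorem \ref{thm:v2}(2), there is then a class $f\in\pi_*S/(p,v_1^L)$ with Hurewicz image $v_1^{L-j}v_2^{sp^n}$.

Naturality of connecting homomorphisms for the inclusion $v_1^{L-j}:BP_*/(p,v_1^j)\to BP_*/(p,v_1^L)$ gives
\[
\delta\delta_L(v_1^{L-j}v_2^{sp^n})=\delta\delta_j(v_2^{sp^n})=\beta_{sp^n/j}.
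\]
So $\beta_{sp^n/j}$ is a permanent cycle. It is nonzero by \cite[Theorem 2.6]{MRW}, and by sparseness no differential hits the 2-line. It therefore detects $\delta\delta_Lf$. This element has order $p$ because it lies in the image of $\delta:\pi_*M\to\pi_{*-1}S$.
\end{proof}

\begin{remark}\label{rmk:limit}
For $p\nmid s$, the class $\beta_{sp^n/j}$ exists only when $j<p^n+p^{n-1}$. So the range in Theorem \ref{thm:beta} is within a factor of $(p+1)/(p-1)$ of the best possible. The bound $j<p^n$ would be the best that can hold for all $s$, since $\beta_{p^n/p^n}$ supports a differential \cite[\S6.4]{Rav}. At $p=3$ the degree of that class is the subject of the Kervaire invariant problem, whose solution is announced in \cite{OAI}.

We have not decided the cases $(p-1)p^{n-1}\leq j<p^n$. They include $\beta_{p^n/p^n-1}$, which reduces to $h_0h_{n+1}$ in the classical Adams spectral sequence \cite[Theorem 9.4]{MRW}. To our knowledge the survival of that family is open. Our bound comes from Lemma \ref{lem:small}, which needs $k+1$ to be a multiple of $p^n$ greater than $m-p^{n+1}$. The value $k+1=m-\ell$ is the smallest such multiple.
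\end{remark}

\end{document}
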